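\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\roman*),itemsep=0.6ex}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}

\title{On stabilised embeddings of concave toric domains into convex ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a four-dimensional concave toric domain embeds symplectically into a convex one, after both are multiplied by $\C$, as soon as each of its inscribed ellipsoids embeds in dimension four. For every rational convex target this criterion is sharp in an explicit range of slopes. For reflexive targets and monotone del Pezzo surfaces we solve the stabilised problem for all concave domains, obtaining in particular the upper bounds left open by McDuff and Siegel in degree at most five. The proof patches ellipsoids to the unrolled collar of a nodal anticanonical curve, and separates the sheets of the resulting immersion in the extra factor.
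\end{abstract}

\maketitle

\section{Introduction}

\subsection{Concave and convex toric domains}

Let $Q=\R^2_{\geq0}$, with coordinates $(x,y)$, and let $\mu(z_1,z_2)=(\pi|z_1|^2,\pi|z_2|^2)$. A subset $K\subset Q$ determines a \emph{toric domain} $X_K=\mu^{-1}(K)\subset\C^2$. The triangle with vertices $(0,0)$, $(A,0)$, $(0,B)$ gives the ellipsoid $E(A,B)$, and the rectangle $[0,A]\times[0,B]$ gives the polydisc $P(A,B)$. Interiors of subsets of $Q$ are taken in $Q$. All embeddings and immersions are symplectic, and those of closed sets are understood to be defined on a neighbourhood.

A region $U\subset Q$ is \emph{concave} if it is bounded by the axes and the graph of a decreasing convex function joining them. For $0<\theta<1$ we set
\[
\ell_U(\theta)=\inf_{(x,y)\in Q\setminus U}\big(\theta x+(1-\theta)y\big),\qquad
T_\theta(U)=\{(x,y)\in Q:\theta x+(1-\theta)y\leq\ell_U(\theta)\}.
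\]
The domains
\[
E_\theta(U)=X_{T_\theta(U)}=E\Big(\frac{\ell_U(\theta)}{\theta},\frac{\ell_U(\theta)}{1-\theta}\Big)\subset X_U
\]
are the \emph{inscribed ellipsoids} of $X_U$.

Throughout, $\Omega\subset Q$ is a convex polygon with rational slopes containing a neighbourhood of the origin in $Q$. We write $\per(\Omega)$ for the sum of the lattice lengths of its edges and $\vol(\Omega)$ for twice its area. By a \emph{monotone target of degree $k$} we mean either
\begin{enumerate}
\item $\Int X_\Omega$, where $\Omega$ is a lattice polygon whose edges are all at lattice distance one from $(1,1)$, and $k=\per(\Omega)=\vol(\Omega)$; or
\item a closed del Pezzo surface with $[\omega]=c_1$ and $c_1^2=k$.
\end{enumerate}
The polygons in (i) are called \emph{reflexive}. They include those of the ball $E(3,3)$, the cube $P(2,2)$, and the ellipsoids $E(2,4)$ and $E(2,3)$.

\subsection{Embedding problems}

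For a symplectic four-manifold $M$ and $N\geq0$, write $X_U\preceq_N M$ if $X_{\lambda U}\times\C^N$ embeds into $M\times\C^N$ for every $\lambda<1$. This relation is understood in the following cases.

\begin{enumerate}
\item For $N=0$ and $M=X_\Omega$, it is equivalent to the inequalities between all ECH capacities. This is a theorem of Cristofaro-Gardiner \cite{CG}, building on work of McDuff on ellipsoids \cite{Mc2}.
\item For $N\geq1$, volume is no longer an obstruction \cite{Gu}, and Hind \cite{Hi} constructed embeddings of ellipsoids by folding. Following \cite{HK,CGH,CGHS}, McDuff and Siegel \cite{MS3} used scattering diagrams of Looijenga pairs to decide when an ellipsoid embeds stably into the ball, or into a monotone del Pezzo surface of degree at least six. In degree at most five they obtained obstructions, and left the matching construction open.
\end{enumerate}
Stabilised polydiscs are treated in \cite{Ir}, and products of toric domains with a closed surface in \cite{SY}. The common generalisation of (i) and (ii) is the following problem, which contains the stabilised ellipsoid embedding problem of \cite{MS3}.

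\begin{prob}\label{prob}
Given $N\geq1$, a concave region $U$, and a convex toric domain or del Pezzo surface $M$, decide whether $X_U\preceq_N M$.
\end{prob}

Our first result applies to every $\Omega$. Call an ellipsoid $E(A,B)$ \emph{short} for $\Omega$ if
\begin{equation}\label{eq:short}
A+B\leq\per(\Omega)\qquad\text{or}\qquad\frac{(A+B)^2}{AB}<\frac{\per(\Omega)^2}{\vol(\Omega)}.
\end{equation}
The second condition says that the eccentricity lies below the accumulation point $a_0$ of \cite{CGHMP}. Call $U$ short if each of its inscribed ellipsoids is contained in a short inscribed ellipsoid. This holds, for example, when all the one-sided slopes of its upper boundary lie in $(-a_0,-1/a_0)$.

\begin{thm}\label{thm:convex}
Let $U$ be concave. If $E_\theta(U)\preceq_0X_\Omega$ for all $\theta$, then $X_U\preceq_NX_\Omega$ for all $N\geq1$. If $U$ is short for $\Omega$ and $N=1$, the converse also holds.
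\end{thm}

Thus, for short $U$, the six-dimensional problem is decided by the ECH capacities of the inscribed ellipsoids, rather than by those of $X_U$. For monotone targets no restriction on $U$ or $N\geq1$ is needed.

\begin{thm}\label{thm:monotone}
Let $M$ be a monotone target of degree $k$, let $U$ be concave, and let $N\geq1$. The following are equivalent:
\begin{enumerate}
\item $X_U\preceq_NM$;
\item $E_\theta(U)\preceq_NM$ for all $\theta$;
\item $\ell_U(\theta)\leq1$ whenever $\theta(1-\theta)\leq1/k$, and $E_\theta(U)\preceq_0M$ whenever $\theta(1-\theta)>1/k$.
\end{enumerate}
They hold in particular if $\ell_U\leq1$ everywhere.
\end{thm}

The four-dimensional condition in (iii) is vacuous for $k\leq4$. For $k\geq5$ it is given explicitly by the infinite staircases of \cite{MSch,CGHMP}. As an example, the region with vertices $(0,0)$, $(6,0)$, $(1,1)$, $(0,6)$ is short for the cube $P(2,2)$ and has $\ell_U\leq1$. Hence $X_U\preceq_1P(2,2)$, although the two volumes are $6$ and $4$.

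We do not solve Problem~\ref{prob} in full. When the target is not monotone and $U$ is not short, we only obtain the sufficient condition of Theorem~\ref{thm:convex}.

\subsection{Strategy of the proof}

We first reduce the construction to dimension four. An \emph{immersion} of a toric domain which is injective on the level sets of a function of $\mu$ gives rise to an embedding after one stabilisation (Lemma~\ref{lem:shear}). This is a variant of Polterovich's lemma in \cite{Gu} and of the lifting step in \cite{Hi}. It is also close in spirit to the path lifting problem for Lagrangian tori of \cite{HZ}.

To produce such an immersion we cut $U$ into diagonal strips. Each strip lies in an inscribed triangle, and the uniqueness of ellipsoid embeddings up to isotopy lets us match neighbouring strips. For the converse in Theorem~\ref{thm:convex}, we examine the cone of curves of a Looijenga pair, as in \cite{GHK}. If a short ellipsoid fails to embed, we find a rational cuspidal curve responsible for this, and its obstruction survives stabilisation by \cite{MS1}.

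In Theorem~\ref{thm:monotone}, the two ends of $U$ need not lie in ellipsoids which embed. We instead wind them around a nodal anticanonical curve. The collar of this curve is enlarged by a Liouville flow, following Biran \cite{Bi} and Opshtein \cite{Op}, and is then unrolled while the divisor at infinity is pushed out of the way.

\section{Proofs of Theorems \ref{thm:convex} and \ref{thm:monotone}}

Since $\preceq_1$ implies $\preceq_N$ for all $N\geq1$, all constructions will be carried out for $N=1$.

\subsection{From immersions to stabilised embeddings}

\begin{lem}\label{lem:shear}
Let $K\subset Q$ be closed and let $f:K\to\R$ be continuous and proper. Suppose that $\iota:X_K\to M$ is an immersion which is injective on each level set of $f\circ\mu$. Then $X_{\Int K}\times\C$ embeds into $M\times\C$.
\end{lem}

\begin{proof}
As $\iota$ is locally injective, the set
\[
D=\{(z,z')\in X_K\times X_K:z\neq z',\ \iota(z)=\iota(z')\}
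\]
is closed. By properness its image in $\R^2$ under $(f\mu,f\mu)$ is closed, and by hypothesis this image misses the diagonal. Choose an increasing sequence $(a_i)_{i\in\Z}$, unbounded in both directions, so fine that no square $[a_i,a_{i+3}]^2$ meets the image. Let $\rho$ be the piecewise linear function with $\rho(a_i)=i$, so that $|\rho f\mu(z)-\rho f\mu(z')|>2$ on $D$. Approximate $\rho f$ on $\Int K$ to within $1/2$ by a smooth function $g$, and put $G=g\circ\mu$. Then $|G(z)-G(z')|>1$ for all pairs in $D$ lying over $\Int K$.

The Hamiltonian flow $\phi^\tau$ of $G$ rotates the fibres of $\mu$, so it is complete on $X_{\Int K}$. Identify $\C$ symplectically with the strip $\{(s,\tau)\in\R^2:0<s<1\}$. Composing the time-one map of the Hamiltonian $\tau G$ with $\iota\times\mathrm{id}$ gives the immersion
\[
(z,s,\tau)\longmapsto\big(\iota(\phi^\tau z),\,s\pm G(z),\,\tau\big),
\]
where the sign is fixed by conventions. If $(z,s,\tau)$ and $(z',s',\tau')$ have the same image, then $\tau=\tau'$ and $|G(z)-G(z')|<1$. As $\phi^\tau$ preserves $G$, the pair $(\phi^\tau z,\phi^\tau z')$ is not in $D$. Hence $z=z'$, and then $s=s'$.
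\end{proof}

\subsection{Arbitrary convex targets}

\subsubsection{Patching inscribed ellipsoids}\label{sec:patch}

Fix $\lambda<\lambda'<\lambda''<1$. Replacing the upper boundary of $\lambda'U$ by a sufficiently fine chain of chords, we obtain a polygonal concave region $V$ with
\begin{equation}\label{eq:V}
\lambda U\subset\Int V,\qquad V\subset\lambda''U.
\end{equation}
For a vertex $P$ of the upper boundary of $V$, let $S_P$ be the segment running from $P$ to an axis in the direction $(-1,-1)$. It is contained in every $T_\theta(V)$ whose hypotenuse passes through $P$.

\begin{lem}\label{lem:germ}
Let $M=\Int X_\Omega$. Let $I\subset(0,1)$ be an interval such that, for all $\theta\in I$, the hypotenuse of $T_\theta(V)$ contains $P$ and $E_\theta(V)$ embeds into $M$. Given embeddings $\iota$ of $E_\theta(V)$ and $\iota'$ of $E_{\theta'}(V)$, with $\theta,\theta'\in I$, there is a symplectomorphism $\psi$ of $M$ such that $\psi\circ\iota'=\iota$ near $X_{S_P}$.
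\end{lem}

\begin{proof}
By \cite[Prop.~1.5]{CG}, any two embeddings of a concave toric domain into $M$ differ by a symplectomorphism of $M$. Apply this to a slight enlargement of $E_\theta(V)$. It follows that the germ along $X_{S_P}$ of an embedding of $E_\theta(V)$, taken modulo symplectomorphisms of $M$, depends only on $\theta$. An embedding of $E_\theta(V)$ is also one of $E_{\theta'}(V)$ for $\theta'$ near $\theta$. So this class is locally constant, hence constant, on $I$.
\end{proof}

\begin{prop}\label{prop:patch}
If $E_\theta(U)\preceq_0X_\Omega$ for all $\theta$, then $X_U\preceq_1X_\Omega$.
\end{prop}

\begin{proof}
Let $P_i=(x_i,y_i)$, $0\leq i\leq n$, be the vertices of the upper boundary of $V$, ordered so that $m_i=x_i-y_i$ decreases. Let $(\theta_i,1-\theta_i)$ be the normal to the edge $P_{i-1}P_i$. Then
\begin{equation}\label{eq:strips}
K_i=V\cap\{m_i\leq x-y\leq m_{i-1}\}\subset T_{\theta_i}(V),\qquad K_i\cap K_{i+1}=S_{P_i}.
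\end{equation}
By \eqref{eq:V}, every $E_\theta(V)$ embeds into $\Int X_\Omega$. Choose embeddings $\iota_i$ of $E_{\theta_i}(V)$. Using Lemma~\ref{lem:germ} with $I=[\theta_i,\theta_{i+1}]$, we arrange inductively that $\iota_{i+1}=\iota_i$ near $X_{S_{P_i}}$. The restrictions of the $\iota_i$ to the $X_{K_i}$ then patch to an immersion of $X_V$. Each level set of $f=x-y$ lies in a single $K_i$, so Lemma~\ref{lem:shear} applies.
\end{proof}

\subsubsection{Rigidity of short ellipsoids}

We use the following obstruction of McDuff and Siegel.

\begin{prop}[{\cite[Thm.~A and Cor.~F]{MS1}}]\label{prop:cusp}
Let $S$ be a smooth projective surface with K\"ahler form $\omega$, and let $p,q\geq1$ be coprime. Suppose that $C\subset S$ is an irreducible rational curve with a $(p,q)$ cusp and $c_1\cdot C=p+q$. If $E(c/p,c/q)\times\C$ embeds into $S\times\C$, then $c\leq[\omega]\cdot C$.
\end{prop}

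\begin{prop}\label{prop:rigid}
If $E(A,B)$ is short for $\Omega$ and $E(A,B)\preceq_1X_\Omega$, then $E(A,B)\preceq_0X_\Omega$.
\end{prop}

\begin{proof}
Assume first that $A+B\leq\per(\Omega)$. Fix $A'<A$ and $B'<B$ with $A'/B'$ rational, and $\varepsilon>0$. By chopping small pieces off the corners of $(1+\varepsilon)\Omega$ other than the origin, we find a Delzant polygon $\Omega'$ whose fan properly refines that of $\bbP^2$, with
\[
\Omega\subset\Omega'\subset(1+\varepsilon)\Omega,\qquad\per(\Omega')>A'+B'.
\]
It suffices to embed $\Int E(A',B')$ into $\Int X_{\Omega'}$.

The toric surface $X$ of $\Omega'$ is an iterated blow-up of $\bbP^2$. Its symplectic class is $\beta=bH-\sum_{i=1}^rb_iE_i$, where $(b;b_1,\dots,b_r)$ is the weight sequence of $\Omega'$ in the sense of \cite[Sec.~2]{CG}. Let $S$ be the blow-up of $\bbP^2$ at $r$ very general points of a nodal cubic, and let $\Gamma\in|-K_S|$ be the strict transform of the cubic.

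We claim that $\beta$ is a K\"ahler class on $S$. We have $\beta^2>0$, $\beta\cdot H>0$ and $\beta\cdot\Gamma=\per(\Omega')>0$. By genericity, $\operatorname{Pic}S\to\operatorname{Pic}\Gamma$ is injective, so every curve meets $\Gamma$. Adjunction then shows that any negative curve other than $\Gamma$ is a $(-1)$-curve. Its class is effective on $X$ by Riemann--Roch, so $\beta$ is positive on it. The claim follows from the Hodge index theorem and Nakai's criterion. Cohomologous symplectic forms on a rational surface are diffeomorphic \cite{Mc1,Sa}. Hence $S$ is symplectomorphic to $X$, and $E(A',B')\times\C$ embeds into $S\times\C$.

Take local coordinates at the node in which $\Gamma=\{z_1z_2=0\}$. Let $\pi:\widetilde S\to S$ be the minimal sequence of toric blow-ups there which extracts the ray through $(B',A')$. Write $F_j$ for the exceptional curves and $v_j=(p_j,q_j)$ for their primitive vectors, in order. Then $-K_{\widetilde S}=\widetilde\Gamma+\sum_jF_j$. Put
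\[
\alpha=\pi^*\beta-\sum_jc_jF_j,\qquad c_j=\min(p_jA',q_jB').
\]
In the basis of total transforms, $\alpha$ has coordinates $(b;b_1,\dots,b_r,w_1,w_2,\dots)$, where $(w_i)$ is the weight sequence of $E(A',B')$.

The function $(p,q)\mapsto\min(pA',qB')$ is superadditive and $v_{j-1}+v_{j+1}=-F_j^2\,v_j$, so $\alpha\cdot F_j\geq0$. The curve $\widetilde\Gamma$ meets the exceptional chain at its two ends, whose vectors have the form $(1,*)$ and $(*,1)$. Therefore
\[
\alpha\cdot\widetilde\Gamma\geq\per(\Omega')-A'-B'>0.
\]

We now show that $\alpha$ is nef. If not, $\alpha\cdot R<0$ for some extremal ray $R$ of the closed cone of curves. By the above, $R$ is not spanned by $\widetilde\Gamma$ or any $F_j$, so it meets all these curves non-negatively. Since $\pi^*\beta$ is nef, $F_j\cdot R>0$ for some $j$, and thus $K_{\widetilde S}\cdot R<0$. The Picard number of $\widetilde S$ is at least three, so by the cone theorem $R$ is spanned by a $(-1)$-curve $\widetilde C$.

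This curve meets the anticanonical cycle exactly once, transversally, at a point of $F_j$. Its image $C\subset S$ is therefore a rational curve with a $(p_j,q_j)$ cusp and $c_1\cdot C=\Gamma\cdot C=p_j+q_j$. As $E(c_j/p_j,c_j/q_j)\subset E(A',B')$, Proposition~\ref{prop:cusp} gives $\alpha\cdot\widetilde C=\beta\cdot C-c_j\geq0$, a contradiction.

Consequently $\alpha^2\geq0$, and $\alpha$ is non-negative on all exceptional classes, since these are effective. This is the criterion for disjoint open balls of capacities $b_i$ and $w_i$ to embed into the open ball of capacity $b$; see \cite[Sec.~1.2]{MSch}. By \cite[Thm.~2.1]{CG}, such a packing exists if and only if $\Int E(A',B')$ embeds into $\Int X_{\Omega'}$. This settles the first case.

Finally, suppose that the second condition in \eqref{eq:short} holds but the first does not. Then $\rho=\per(\Omega)/(A+B)$ is less than $1$, and the first case gives $E(\rho A,\rho B)\preceq_0X_\Omega$. Comparing volumes, $\rho^2AB\leq\vol(\Omega)$, which contradicts the second condition.
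\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
The first assertion is Proposition~\ref{prop:patch}. For the converse, apply Proposition~\ref{prop:rigid} to the short inscribed ellipsoids of $X_U$.
\end{proof}

\subsection{Monotone targets}

\subsubsection{Obstructions}\label{sec:obs}

Let $\Omega$ be reflexive. Smoothing the $A_n$ points of its toric surface, by nodal trades near the corresponding corners, gives a closed monotone target $M_\Omega$ of the same degree which contains $X_{\lambda\Omega}$ for any given $\lambda<1$. Every closed monotone target of degree $k\geq5$ arises in this way, and for $k\geq5$ the spaces $X_\Omega$ and $M_\Omega$ have the same four-dimensional ellipsoid embedding function \cite{CGHMP}. The following statement, proved by McDuff and Siegel for closed targets, therefore holds for all monotone targets.

\begin{prop}[{\cite[Cor.~C]{MS2}, \cite[Thm.~E and the remark following it]{MS3}}]\label{prop:MS}
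Let $M$ be a monotone target of degree $k$, and suppose that $E(A,B)\preceq_NM$ for some $N\geq1$. If $(A+B)^2<kAB$, then $E(A,B)\preceq_0M$. Otherwise $AB\leq A+B$.
\end{prop}

\subsubsection{The collar of a nodal anticanonical curve}

Write $M=X\setminus\Delta$, as follows. In the closed case $X=M$ and $\Delta=\emptyset$. In the reflexive case $X$ is the toric K\"ahler orbifold of $\Omega$, and $\Delta$ is the union of the divisors over the edges not on the axes. Note that $\Delta$ contains the singular points of $X$.

On $\Lambda=\{(x,y)\in Q:\min(x,y)<1\}$ we use the functions
\[
h=\min(x,y),\qquad t=\frac{x-y}{1-h}.
\]
The ray from $(1,1)$ through $(x,y)$ meets the boundary of $Q$ at $(t,0)$ if $t\geq0$, and at $(0,-t)$ if $t\leq0$. We write $\varphi_1,\varphi_2\in\R/\Z$ for the angles conjugate to $x,y$.

The integral affine map
\[
(x,y)\longmapsto\big((2-k)x-y+k,\ x\big)
\]
fixes $(1,1)$ and carries $\{-k<t<0\}$ onto $\{0<t<k\}$, preserving $h$ and adding $k$ to $t$. Let $\cN$ be obtained from $X_\Lambda\cap\{|t|<k\}$ by gluing along the induced symplectomorphism. On $\cN$, the function $t$ takes values in $\R/k\Z$. The locus $\Gamma_0=\{h=0\}$ is a symplectic sphere of area $k$ with one orthogonal double point. The form
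\[
\eta_0=(x-1)\,d\varphi_1+(y-1)\,d\varphi_2
\]
descends to a primitive of $\omega$ on $\cN\setminus\Gamma_0$. Its integral over a shrinking meridian tends to $-1$, so $[\omega]$ is dual to $\Gamma_0$ and $\Gamma_0^2=k$.

\begin{lem}\label{lem:collar}
For every $t_*\in(0,k)$ there is an embedding $j_0:\cN\to X$ such that $j_0^{-1}(\Delta)$ is a finite union of discs $\{t=t_*,\ \varphi_1=\mathrm{const}\}$.
\end{lem}

\begin{proof}
Choose an irreducible anticanonical curve $\Gamma\subset X$ with one node, which meets $\Delta$ transversally and away from the node and the toric fixed points. For $k\geq3$, a general tangent hyperplane section of the anticanonical model will do. For $k\leq2$ we have $\Delta=\emptyset$, and such a curve exists for a general complex structure. After a small perturbation \cite[Lem.~2.3]{Go}, $\Gamma$ crosses itself and $\Delta$ orthogonally.

The curves $\Gamma$ and $\Gamma_0$ have the same area and self-intersection. Choose Darboux charts at the crossings in which the branches are the coordinate axes. The resulting local identifications extend over $\Gamma_0$ and its normal bundle. The symplectic neighbourhood theorem then gives an embedding $j_0$ of a thin neighbourhood of $\Gamma_0$ onto one of $\Gamma$, under which $\Delta$ has the required form.

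Since $[\omega]$ is dual to $\Gamma$, there is a primitive $\eta$ of $\omega$ on $X\setminus\Gamma$. The space $\cN\setminus\Gamma_0$ is a torus bundle over an annulus whose monodromy has trace $2-k\neq2$. Its first real cohomology is therefore generated by the class of $dt$. After adding an exact form to $\eta$, we may assume that near $\Gamma_0$
\[
j_0^*\eta=\eta_1:=\eta_0+u(t)\,dt,
\]
with $u$ compactly supported in $(0,k)\setminus\{t_*\}$.

The Liouville field of $\eta_1$ is $(x-1)\partial_x+(y-1)\partial_y$, plus a field tangent to the torus fibres which vanishes near $t=t_*$. Its backward flow is defined for all time, preserves $t$, and shrinks $1-h$ exponentially. Starting from any punctured neighbourhood of $\Gamma_0$, it thus sweeps out $\cN\setminus\Gamma_0$. It also preserves the discs in the statement.

We may further assume that the Liouville field of $\eta$ is tangent to $\Delta$, that is, that $\eta$ vanishes on the symplectic normal bundle of $\Delta$. This already holds near $\Gamma$. To achieve it elsewhere, first add an exact form making $\eta$ the radial primitive in a toric chart at each fixed point on $\Delta$. Then add $dF$, where $F$ vanishes on $\Delta$ and has normal derivative $-\eta$.

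The backward Liouville flow on $X\setminus\Gamma$ is complete, because it points away from $\Gamma$. Extend $j_0$ to $\cN$ by requiring it to intertwine the two backward flows. Both flows rescale $\omega$ by the same factor, so the extension is symplectic. It is injective because a trajectory crosses the boundary of a thin neighbourhood $\{h\leq\mathrm{const}\}$ at most once. Finally, $\Delta$ is invariant under the flow, so its preimage is as claimed.
\end{proof}

\subsubsection{Unrolling the collar}

For $0<\delta<1$, let $\Lambda_\delta=\{h\leq\delta\}\subset\Lambda$. The function $t$ is continuous and proper on $\Lambda_\delta$.

\begin{prop}\label{prop:unroll}
Let $0<\delta<1$, and let $A,B>0$ satisfy $A+B<k$. There is an immersion $j:X_{\Lambda_\delta}\to M$ which is injective on $\{-B\leq t\leq A\}$ and on every level set of $t$.
\end{prop}

\begin{proof}
Choose $A<a_0<t_*<a_0'<k-B$, and take $j_0$ from Lemma~\ref{lem:collar}. On $\{a_0'-k\leq t\leq a_0\}$, the map $j_0$ is injective and misses $\Delta$; we set $j=j_0$ there. It remains to extend $j$ over $t\geq a_0$. The extension over $t\leq a_0'-k$ is the same with the coordinates exchanged.

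We first remove the corner of $\cN$. Fix $\delta<\delta''<\delta'<1$ and $0<\varepsilon<\min(A,B)$. Perform a nodal trade at the corner, and slide the node along the diagonal to a height between $\delta'$ and $1$; see \cite[Sec.~6]{Sy} and \cite[Ch.~8]{Ev}. This changes the torus fibration of $\cN$ only inside $\{|t|<\varepsilon/2\}$. Below the node, the half $x<y$ is now attached to the half $x>y$ by $(x,y)\mapsto(2x-y,x)$.

The part $h<\delta'$ of the new base is therefore the affine cylinder obtained from the strip $0\leq y<\delta'$ by identifying $(x,y)$ with $(x+k(1-y),y)$. It is also the base of the quotient $\cC$ of $X_\Lambda\cap\{t>0,\ y<\delta'\}$ by
\[
(x,y,\varphi_1,\varphi_2)\longmapsto\big(x+k(1-y),\,y,\,\varphi_1,\,\varphi_2+k\varphi_1\big).
\]
A toric fibration over a cylinder is determined by its affine base. Over a contractible part of the base, two identifications differ by a Hamiltonian translation of the fibres, which can be cut off. We thus obtain an embedding $j_1:\cC\to X$ which agrees with $j_0$ on $\varepsilon\leq t\leq k-\varepsilon$ and sends the rest of $\cC$ into $j_0(\{|t|<\varepsilon\})$. Writing
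\[
\pr=(t,\varphi_1):\cC\longrightarrow\mathbb{T}=\R/k\Z\times\R/\Z,
\]
we have $j_1^{-1}(\Delta)=\pr^{-1}(Z)$ for a finite subset $Z$ of the circle $t=t_*$.

We next move $Z$ out of the way. On a level set of $y$, the symplectic form of $\cC$ restricts to $(1-y)\,dt\wedge d\varphi_1$. Let $\chi(y)$ be a cut-off function equal to $1$ for $y\leq\delta''$ and to $0$ near $\delta'$. For a function $g$ on $\mathbb{T}$, the flow of $\chi(y)(1-y)\,g\circ\pr$ preserves $y$, and covers the Hamiltonian flow of $g$ where $y\leq\delta''$. In this way Hamiltonian isotopies of $\mathbb{T}$ lift to $\cC$.

Put $a_i=a_0+ik/2$. We choose inductively Hamiltonian diffeomorphisms $\psi_i$ of $\mathbb{T}$, generated away from the circle $t=a_i$, so that $\psi_i\cdots\psi_0(Z)$ misses the band $a_i\leq t\leq a_{i+1}$. This is possible because $\psi_{i-1}\cdots\psi_0(Z)$ is a finite subset of the complement of that circle, which is connected. Let $\Psi_i$ be the lift of $\psi_i$ and let $q$ be the quotient map onto $\cC$. Define
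\[
j=j_1\circ\Psi_0^{-1}\circ\dots\circ\Psi_i^{-1}\circ q\qquad\text{on }\{a_i\leq t\leq a_{i+1},\ y<\delta''\}.
\]
Since $\Psi_i$ is the identity near $t=a_i$, consecutive definitions agree there. Each is injective, and misses $\Delta$ by the choice of $\psi_i$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:monotone}}

Clearly (i) implies (ii). For $E(A,B)=E_\theta(U)$ we have $AB/(A+B)=\ell_U(\theta)$ and $AB/(A+B)^2=\theta(1-\theta)$, so (ii) implies (iii) by Proposition~\ref{prop:MS}.

Now take $V$ as in \eqref{eq:V}. If $\delta=\max\ell_V<1$, then $V\subset\Lambda_\delta$. Proposition~\ref{prop:unroll} and Lemma~\ref{lem:shear}, with $f=t$, then embed $X_{\lambda U}\times\C$ into $M\times\C$. This proves the last assertion of the theorem, and also that (iii) implies (i) when $k\leq4$.

Assume then that (iii) holds, that $k\geq5$, and that $\max\ell_V\geq1$. By Section~\ref{sec:obs} it suffices to treat $M=\Int X_\Omega$. Let $J=\{\theta:\theta(1-\theta)>1/k\}$. By \eqref{eq:V}, $E_\theta(V)$ embeds into $M$ for $\theta\in J$, and $\ell_V<1$ outside $J$. We may therefore choose $\theta_-<\theta_+$ in $J$, not normal to any edge of $V$, such that $\ell_V(\theta_\pm)<1$ and $\ell_V(\theta_*)\geq1$ for some $\theta_*$ between them.

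Let $P_0,\dots,P_n$ be the vertices of $V$ on the hypotenuses of the $T_\theta(V)$, for $\theta_-\leq\theta\leq\theta_+$. Define $m_i$, $\theta_i$ and $K_1,\dots,K_n$ as in \eqref{eq:strips}. The linear function $\theta\mapsto\theta x_0+(1-\theta)y_0$ is less than $1$ at $\theta_-$ and at least $1$ at $\theta_*$. Hence $m_0>0$ and $y_0\leq\ell_V(\theta_-)$. In the same way, $m_n<0$ and $x_n\leq\ell_V(\theta_+)$. Set
\[
K_0=Q\cap\{x-y\geq m_0,\ y\leq y_0\},\qquad K_{n+1}=Q\cap\{x-y\leq m_n,\ x\leq x_n\}.
\]
Then $K=K_0\cup\dots\cup K_{n+1}$ contains $V$.

Write $E_{\theta_-}(V)=E(A,B)$ and $\delta=\ell_V(\theta_-)$, so that
\[
A+B=\frac{\delta}{\theta_-(1-\theta_-)}<k.
\]
Let $\iota_0$ be the immersion of Proposition~\ref{prop:unroll} for these data. Both $K_0$ and $T_{\theta_-}(V)$ lie in $\Lambda_\delta$. Moreover, $(1,1)$ lies above the hypotenuse of $T_{\theta_-}(V)$, so a ray from $(1,1)$ which enters this triangle stays in it until it meets an axis. Thus $-B\leq t\leq A$ on the triangle, and $\iota_0$ restricts to an embedding of $E_{\theta_-}(V)$.

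Define $\iota_{n+1}$ likewise from $\theta_+$, and choose embeddings $\iota_i$ of $E_{\theta_i}(V)$ for $1\leq i\leq n$. By Lemma~\ref{lem:germ}, after composing with symplectomorphisms of $M$, we have $\iota_i=\iota_{i+1}$ near $X_{S_{P_i}}$ for $0\leq i\leq n$. These maps patch to an immersion $\iota:X_K\to M$. Finally, define
\[
f=\begin{cases}
m_0+\max\big(0,\,t-t(P_0)\big)&\text{on }K_0,\\
x-y&\text{on }K_1\cup\dots\cup K_n,\\
m_n+\min\big(0,\,t-t(P_n)\big)&\text{on }K_{n+1}.
\end{cases}
\]
This function is proper. It is continuous because $t\leq t(P_0)$ on $S_{P_0}$ and $t\geq t(P_n)$ on $S_{P_n}$.

A level set with $m_n<f<m_0$ lies in one of $K_1,\dots,K_n$, where $\iota$ is injective. The level set $f=m_0$ lies in $K_0\cap\{0<t\leq A\}$, and each higher one lies in a level set of $t$ in $K_0$. On all of these $\iota_0$ is injective. The levels $f\leq m_n$ are symmetric. Lemma~\ref{lem:shear} now embeds $X_{\lambda U}\times\C$ into $M\times\C$, which proves (i). \qed

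\begin{cor}
Let $M$ be a monotone target of degree $k$, let $N\geq1$, and suppose that $(A+B)^2\geq kAB$. Then $E(A,B)\preceq_NM$ if and only if $AB\leq A+B$. In particular, the lower bounds of \cite{MS3} are sharp for the monotone blow-ups of $\bbP^2$ at $4,5,6,7$ and $8$ points.
\end{cor}

\begin{proof}
Necessity is Proposition~\ref{prop:MS}. If $AB\leq A+B$, then $(1,1)$ is not interior to the moment triangle $U$ of $E(A,B)$. Hence $\ell_U\leq1$, and Theorem~\ref{thm:monotone} applies.
\end{proof}

\end{document}
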